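\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Internal gravity-capillary solitary waves at every subcritical speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study solitary waves on the interface between two irrotational fluid layers in a horizontal channel, with gravity and interfacial tension. The known existence results give waves of small amplitude with nearly critical speed. We prove that a solitary wave exists at every subcritical speed if neither layer is deeper than $\sqrt2$ times the capillary length. As the speed tends to zero, the interface comes arbitrarily close to a wall. The constant $\sqrt2$ is optimal: slow solitary waves whose interface is a graph exist if one layer is shallower than this depth, and do not exist if both are deeper. For equal depths, and for surface waves, this gives a necessary and sufficient condition for existence at all subcritical speeds. The proof combines a mountain pass argument with a bound for the slope, which is derived from two inequalities for the flow force.
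\end{abstract}

\section{Introduction}
\subsection{Internal waves}
A fluid of density $\rho_1$ and depth $h_1$ rests on a fluid of density $\rho_2>\rho_1$ and depth $h_2$, between two rigid horizontal walls. Both fluids are ideal, the flow is irrotational, and the interface has tension $\sigma>0$. For a wave of speed $c$ we use the parameters of Nilsson \cite{N},
\[
\rho=\frac{\rho_1}{\rho_2},\qquad h=\frac{h_2}{h_1},\qquad
\alpha=\frac{gh_1(1-\rho)}{c^2},\qquad \beta=\frac{\sigma}{h_1\rho_2c^2}.
\]
In dimensionless variables moving with the wave, the profile $\eta$ and the velocity potentials satisfy
\begin{align}
&\Delta\phi_1=0\ \text{ for }\eta<y<1,\qquad \Delta\phi_2=0\ \text{ for }-h<y<\eta,\label{e1}\\
&\phi_{1y}=0\ \text{ on }y=1,\qquad \phi_{2y}=0\ \text{ on }y=-h,\qquad
\phi_{iy}=(\phi_{ix}-1)\eta_x\ \text{ on }y=\eta,\label{e2}\\
&\beta(\sin\theta)_x=\alpha\eta+\tfrac12(q_2^2-1)-\tfrac\rho2(q_1^2-1).\label{bern}
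\end{align}
Here $\theta=\arctan\eta_x$, and $q_i$ is the value of $|(\phi_{ix}-1,\phi_{iy})|$ on the interface. By a \emph{solitary wave} we mean a solution with $\eta\not\equiv0$ and $-h<\eta<1$, of class $C^2$ up to the boundary, such that $\eta$ and $\nabla\phi_i$ tend to zero uniformly as $|x|\to\infty$. The value $\rho=0$ is allowed and describes surface waves. In that case the upper fluid and the lid are omitted throughout.

The speed is \emph{subcritical} if it is below the minimum phase speed of linear waves, that is, if $\alpha+\beta k^2>k(\rho\coth k+\coth hk)$ for all $k\in\R$. Put
\[
\alpha_0=\rho+\frac1h,\qquad \beta_0=\frac{\rho+h}{3}.
\]
For $\beta\ge\beta_0$ the speed is subcritical exactly when $\alpha>\alpha_0$. The Bond number $B=\alpha/\beta=g(\rho_2-\rho_1)h_1^2/\sigma$ does not involve $c$. A given pair of layers therefore corresponds to a ray in the $(\beta,\alpha)$-plane, with the slow waves at its far end. We ask whether there is a solitary wave at every subcritical point of this ray.

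\subsection{Previous work on surface waves}
Amick and Kirchg\"assner \cite{AK} constructed waves of depression for $\beta>\beta_0$ and $\alpha$ slightly larger than $\alpha_0$. Small waves near the rest of the boundary of the subcritical region were found in \cite{IK,BGT,BG}. Buffoni \cite{Bu} and Groves and Wahl\'en \cite{GW} obtained solitary waves by minimizing the energy at fixed momentum, which has to be small. Waves of finite amplitude were computed by Hunter and Vanden-Broeck \cite{HV}.

The global theory of pure gravity waves \cite{ATo} relies on monotonicity of the profile, which is generally unavailable with surface tension; see the discussion in \cite{SWZ}. For instance, the recent global continuation of solitary waves with a point vortex by Du and Zou \cite{DZ} leaves splitting of the profile as an alternative. We know of no earlier existence proof for irrotational gravity-capillary solitary waves without a smallness assumption.

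\subsection{Previous work on internal waves}
Kirrmann \cite{KM} and Sun and Shen \cite{SS} treated $\beta>\beta_0$ with $\alpha-\alpha_0$ small. Nilsson \cite{N}, the work closest to ours, used a center manifold reduction to study this $0^2$ resonance, the real 1:1 resonance near $(\beta_0,\alpha_0)$ and the Hamiltonian-Hopf bifurcation. In the first two regimes the case $\rho h^2\approx1$ needs a separate analysis. Chen and Walsh \cite{CW} studied the stability of these waves, Sinambela \cite{Si} added constant vorticity, and Breit and Wahl\'en \cite{BW} treated two layers with a free surface variationally. All of these waves have small amplitude. Global results are known for solitary waves without tension \cite{ATu} and for periodic waves with tension \cite{ASW}. Large solitary waves with tension were computed by Laget and Dias \cite{LD}.

\subsection{Outline of this paper}
Let $h_{\min}=\min(1,h)$ and $h_{\max}=\max(1,h)$ if $\rho>0$, and let $h_{\min}=h_{\max}=h$ if $\rho=0$. Our first result removes the smallness assumption in an explicit unbounded region of the parameter plane.

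\begin{theorem}\label{main}
Let $0\le\rho<1$ and $h>0$, and suppose that
\begin{equation}\label{hyp}
\alpha>\alpha_0,\qquad \alpha h_{\max}^2\le2\beta .
\end{equation}
Then there is a smooth solitary wave with $\eta\in H^1(\R)$, $\nabla\phi_i\in L^2$ and $\cos\theta\ge 3\beta_0/(4\beta)$.
\end{theorem}

Since $3\beta_0\le\alpha_0h_{\max}^2$, condition \eqref{hyp} implies that
\begin{equation}\label{eps}
\epsilon:=\frac{3\beta_0}{2\beta}\le\frac{\alpha_0}{\alpha}<1 .
\end{equation}
In physical terms, if $g(\rho_2-\rho_1)h_i^2\le2\sigma$ for each layer, then there is a solitary wave whenever
\[
0<c^2<\frac{g(\rho_2-\rho_1)}{\rho_1/h_1+\rho_2/h_2},
\]
and this is the whole subcritical range. Our second result shows that these waves become as large as the channel permits, and that the constant $2$ cannot be increased.

\begin{theorem}\label{slow}
Fix $0\le\rho<1$, $h>0$ and $B>0$, and let $\alpha=B\beta$.
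\begin{enumerate}
\item[(i)] Let $\kappa>0$. For all sufficiently large $\beta$, the interface of every solitary wave comes within distance $\kappa$ of a wall.
\item[(ii)] If $Bh_{\min}^2>2$, then for all sufficiently large $\beta$ there is no solitary wave.
\item[(iii)] If $Bh_{\min}^2<2$ and $A>h_{\min}$, then for all sufficiently large $\beta$ there is a solitary wave with $|\eta|\le A$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $h=1$ or $\rho=0$. Solitary waves exist at every subcritical speed if and only if $g(\rho_2-\rho_1)h_2^2\le2\sigma$.
\end{corollary}

The threshold has a simple explanation. A static meniscus satisfies $1-\cos\theta=B\eta^2/2$, so it can reach a wall at distance $d$ without overturning exactly when $Bd^2\le2$. We do not claim this heuristic as new; for surface waves compare \cite{Be,HV}.

For unequal depths we do not settle whether $Bh_{\min}^2\le2$ already gives waves at all subcritical speeds. We prove nothing about the symmetry or monotonicity of the waves. As in \cite{N}, the interface is a graph, so Theorem \ref{slow}(ii) does not concern overhanging waves.

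In section \ref{form} we set up a regularized variational problem and prove the a priori bounds. The waves are constructed in section \ref{mp}, and parts (i) and (ii) of Theorem \ref{slow} are proved in section \ref{non}. The appendices contain an elementary inequality and an estimate that is needed only for $\rho=0$.

\section{Variational formulation of the traveling wave problem}\label{form}
\subsection{The kinetic energy of one layer}
Let $d>0$, $0<\mu<1$ and $\zeta\in H^1(\R)\cap C^{1,\mu}(\R)$, with $D=d+\zeta>0$. Let $\Omega=\{0<y<D(x)\}$ and let $\Gamma$ be its upper boundary. Denote by $\psi\in H^1(\Omega)$ the harmonic function with $\psi=0$ on $y=0$ and $\psi=\zeta$ on $\Gamma$. Then $\Psi=y-\psi$ is the unique bounded harmonic function with boundary values $0$ and $d$. We set
\[
K(\zeta)=\frac12\iint_\Omega|\nabla\psi|^2,\qquad q=|\nabla\Psi|\big|_\Gamma,\qquad b=\psi_y|_{y=0}.
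\]
The Schauder estimates \cite[section 8.11]{GT} bound $\Psi$ in $C^{1,\mu}(\overline\Omega)$ in terms of $d$, $\norm{\zeta}_{C^{1,\mu}}$ and $\inf D$. In particular $\nabla\psi\to0$ as $|x|\to\infty$. Together with uniqueness, they also show that $q_n\to q$ locally uniformly if $\zeta_n\to\zeta$ locally uniformly with $\norm{\zeta_n}_{C^{1,\mu}}$ and $1/\inf D_n$ bounded.

The vector field $Q=(-\psi_x\psi_y,\frac12(\psi_x^2-\psi_y^2))$ is divergence free, and $|Q|=\frac12|\nabla\psi|^2$. Since $\Psi_x=-\zeta_x\Psi_y$ on $\Gamma$,
\begin{equation}\label{flux}
(\nabla\psi+Q)\cdot(-\zeta_x,1)=\tfrac12(1-q^2)\quad\text{on }\Gamma .
\end{equation}
In the coordinates $(x,y/D)$, $K$ is the minimum of a coercive quadratic functional whose coefficients depend smoothly on $\zeta\in W^{1,\infty}$. Hence $K$ is smooth on $\{\zeta\in H^2(\R):D>0\}$. Differentiating at the minimizer gives
\begin{equation}\label{dK}
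K'(\zeta)\chi=\iint_\Omega(\nabla\psi+Q)\cdot\nabla(\chi y/D).
\end{equation}
By \eqref{flux} this equals $\frac12\int(1-q^2)\chi\,dx$ when $\chi$ has compact support.

\begin{lemma}\label{kin}
Let $\zeta\in H^2(\R)$, $D>0$ and $\xi=\zeta y/D$. With a constant $C$ depending only on $d$,
\begin{gather}
\int\frac{\zeta^2}{2D}\,dx\le K(\zeta)\le\int\frac{\zeta^2+d^2\zeta_x^2/3}{2D}\,dx,\qquad
0\le K'(\zeta)\zeta\le(2+\norm{\nabla\xi}_\infty)K(\zeta),\label{K1}\\
K(\zeta)\le C\norm{\zeta}_{H^1}\big(K'(\zeta)\zeta\big)^{1/2},\label{K2}\\
3K(\zeta)-K'(\zeta)\zeta\le\int\Big(\frac{\zeta^2}{2d}+\frac d4\zeta_x^2\Big)dx.\label{K3}
\end{gather}
\end{lemma}

\begin{proof}
The lower bound for $K$ is the Cauchy--Schwarz inequality on vertical segments. The upper bound is Dirichlet's principle with the competitor $\xi$. By \eqref{dK} we have $K'(\zeta)\zeta=2K+\iint Q\cdot\nabla\xi$, which gives the last inequality in \eqref{K1}. The function $\xi-y+d$ vanishes on $\Gamma$ and equals $d$ on $y=0$, so $\iint Q\cdot\nabla(\xi-y)=\frac d2\int b^2$. Therefore
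\begin{equation}\label{neh}
K'(\zeta)\zeta=\frac12\iint(3\psi_x^2+\psi_y^2)+\frac d2\int b^2\,dx\ge0 .
\end{equation}

Put $f=\zeta$ where $\zeta\le0$ and $f=d\zeta/D$ where $\zeta>0$, and let $\Xi=f+(\zeta-f)y/D$. We claim that
\begin{equation}\label{Xi}
\int_0^D\Xi_x^2\,dy\le d\zeta_x^2,\qquad \frac{\zeta(\zeta-f)}D+\frac{f^2}{2d}\le\frac{\zeta^2}{2d}.
\end{equation}
This is clear where $\zeta\le0$. Where $m=D/d>1$, the two left-hand sides are
\[
d\zeta_x^2\,\frac{4m^2-2m+1}{3m^3}\qquad\text{and}\qquad\frac{\zeta^2}{2d}\,\frac{2m-1}{m^2},
\]
and the claim follows from $3m^3-4m^2+2m-1=(m-1)(3m^2-m+1)\geq0$ and $2m-1\le m^2$. Green's formula gives
\begin{equation}\label{green}
\iint|\nabla\psi|^2=\iint\nabla\psi\cdot\nabla\Xi+\int bf\,dx .
\end{equation}
Since $\norm{\nabla\Xi}_{L^2}+\norm f_{L^2}\le C\norm\zeta_{H^1}$, \eqref{K2} follows from \eqref{neh} and \eqref{green}. The same two identities yield
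\[
3K-K'(\zeta)\zeta=\iint\psi_y^2-\frac d2\int b^2\,dx
=\iint\psi_x(\Xi_x-\psi_x)+\int\Big(\frac{\zeta(\zeta-f)}D+bf-\frac d2b^2\Big)dx .
\]
Now $\psi_x(\Xi_x-\psi_x)\le\Xi_x^2/4$ and $bf-db^2/2\le f^2/(2d)$, so \eqref{Xi} proves \eqref{K3}.
\end{proof}

\subsection{The flow force of one layer}
Suppose in addition that $\zeta\in C^2$. Let $w$ be a holomorphic function of $z=x+iy$ with $\im w=\Psi$, so that $w'=\Psi_y+i\Psi_x$. On $\Gamma$ we have $w'=qe^{-i\theta}$, where $\theta=\arctan\zeta_x$. The function $\Psi_y$ is positive on $\partial\Omega$ by the Hopf lemma and tends to $1$ at infinity, so $\inf\re w'>0$. The level sets of $\Psi$ are therefore graphs, along which $\re w$ increases from $-\infty$ to $\infty$. Thus $w$ maps $\Omega$ conformally onto the strip $0<\im w<d$. Define
\[
Z(z)=\int_0^z(w')^2\,dz,\qquad T(x)=\im Z(x+iD(x))=\int_0^{D(x)}(\Psi_y^2-\Psi_x^2)\,dy .
\]
The function $Z$ is real on $y=0$, and $T\to d$ at infinity. Along $\Gamma$,
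\begin{equation}\label{dZ}
dZ=q^2(1-i\zeta_x)\,dx,\qquad T_x=-q^2\zeta_x .
\end{equation}
The function $\im Z$ is the kinematic part of the flow force function, which has been used for gravity waves in \cite{KLW,Lo}, in \cite{Lo} also as a coordinate. The next lemma uses no dynamic boundary condition.

\begin{lemma}\label{force}
Let $\theta_m=\max|\theta|$. For every $x$,
\begin{equation}\label{T}
T(x)\ge\Big(\frac{\sin\theta_m}{\theta_m}\Big)^2\frac{d^2}{D(x)}\qquad\text{and}\qquad T(x)\ge\frac{d^2}{\sup D}.
\end{equation}
\end{lemma}

\begin{proof}
The harmonic function $\vartheta=-\arg w'$ vanishes on $y=0$ and equals $\theta$ on $\Gamma$. Hence $|\vartheta|\le\theta_m\Psi/d$. We integrate $dZ=w'dw$ and $dz=dw/w'$ along the level curve of $\re w$ that ends at $x+iD(x)$, and obtain
\[
T(x)=\int_0^d|w'|\cos\vartheta\,d\Psi,\qquad D(x)=\int_0^d|w'|^{-1}\cos\vartheta\,d\Psi .
\]
By the Cauchy--Schwarz inequality $TD\ge\big(\int_0^d\cos(\theta_m\Psi/d)\,d\Psi\big)^2$, which is the first bound.

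For the second bound we may assume that $T_0=\inf T<d$, because $\sup D\ge d$. Then $T_0=T(x_0)>0$ for some $x_0$. The derivative $dZ/dw=w'$ is bounded and its real part has a positive lower bound, so $Z$ is a bi-Lipschitz function of $w$ on the strip. Its image is the region between the real axis and the curve $Z(\Gamma)$, which is a graph by \eqref{dZ}. With $Z=X+iY$, this region contains the flat strip $0<Y<T_0$. On that strip consider
\[
v=\frac{d}{T_0}\,Y-\Psi .
\]
This function is bounded, harmonic and $C^1$ up to the boundary, and it vanishes for $Y=0$. Its trace $v_*=v(\cdot,T_0)$ is nonnegative and vanishes at $X_0=\re Z(x_0+iD(x_0))$.

Let $k_n=n\pi/T_0$ and let $v_n(X)$ be the coefficient of $\sin k_nY$ in the sine series of $v$. Then $v_n''-k_n^2v_n=2(-1)^nk_nv_*/T_0$. Being bounded, $v_n$ is a constant multiple of the convolution of $e^{-k_n|X|}$ with $v_*\ge0$. It follows that $|v_n'|\le k_n|v_n|$. Since $v(X_0,\cdot)$ vanishes at both ends, Parseval's identity on the segment $X=X_0$ gives
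\[
0\le\int_0^{T_0}(v_Y^2-v_X^2)\,dY=-\frac{d^2}{T_0}+\im\int\Big(\frac{dw}{dZ}\Big)^2dZ=-\frac{d^2}{T_0}+D(x_0).
\]
The last step uses $(dw/dZ)^2dZ=dz$. Thus $T_0\ge d^2/\sup D$.
\end{proof}

\subsection{The regularized problem}
We measure height in each layer from its own wall. The two layers then have the data
\[
(r_1,d_1,\zeta_1)=(\rho,1,-\eta),\qquad (r_2,d_2,\zeta_2)=(1,h,\eta),
\]
where $r_i$ is the relative density. Thus $\alpha_0=\sum r_i/d_i$ and $3\beta_0=\sum r_id_i$. In these coordinates \eqref{e1}--\eqref{e2} say that $\nabla\phi_i=(\psi_{iy},-\psi_{ix})$, and the two meanings of $q_i$ agree. Only \eqref{bern} remains to be solved. We write $p=\eta_x$, and we assume from now on that $\alpha>\alpha_0$ and $\beta>\beta_0$.

Let $F_0(p)=\sqrt{1+p^2}-1$. Let $F$ be a smooth even function, equal to $F_0$ near $0$, such that $F''\ge F_0''$ and $F''$ is nonincreasing on $[0,\infty)$. Then
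\[
F_0\le F\le pF'\le2F,\qquad pF'\ge pF_0',\qquad pF'-F\ge1-\cos\theta .
\]
A choice other than $F=F_0$ is needed only in section \ref{slowex}. For $\delta>0$ and $\eta$ in $\U=\{\eta\in H^2(\R):D_i>0\text{ in each layer}\}$, put
\[
\E(\eta)=\int\Big(\frac\alpha2\eta^2+\beta F(p)+\frac\delta2p_x^2\Big)dx,\qquad \K(\eta)=\sum r_iK_i(\zeta_i).
\]
Note that $\E(\eta)\le\E'(\eta)\eta\le2\E(\eta)$ and $\norm\eta_{H^2}^2\le C_\delta\E(\eta)$. By \eqref{K1} there is $a\in(0,1)$, independent of $\delta$, such that
\begin{equation}\label{small}
\K(\eta)\le(1-a)\E(\eta),\quad \K'(\eta)\eta\le(1-a)\E'(\eta)\eta\qquad\text{if }\norm\eta_{W^{1,\infty}}\le a .
\end{equation}
The critical points of $\E-\K$ are the solutions in $\U$ of
\begin{equation}\label{reg}
V_x=\alpha\eta+\tfrac12(q_2^2-1)-\tfrac\rho2(q_1^2-1),\qquad V:=\beta F'(p)-\delta p_{xx}.
\end{equation}
For such a solution $\eta_{xxxx}\in L^2+L^\infty$, so $\eta_{xx}$ is bounded and continuous. The equation then shows that $\eta$ has four bounded continuous derivatives. The first three tend to zero at infinity by interpolation. Multiplying \eqref{reg} by $2p$ and using \eqref{dZ}, we obtain the conservation of flow force,
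\[
2\beta(pF'-F)+\delta(p_x^2-2pp_{xx})+\sum r_i(T_i+D_i-2d_i)=\alpha\eta^2 .
\]
The term containing $\delta$ is nonnegative wherever $pp_{xx}\le0$. Hence
\begin{equation}\label{ff}
2\beta(1-\cos\theta)+\sum r_i(T_i+D_i-2d_i)\le\alpha\eta^2\qquad\text{where $p=0$ or $|p|$ is maximal.}
\end{equation}
If $\inf D_i<d_i$, we apply this at a minimum of $D_i$, where $|\eta|\le h_{\max}$, and use the first bound in \eqref{T}. This gives
\begin{equation}\label{wall}
D_i\ge\frac{4r_id_i^2}{\pi^2(\alpha h_{\max}^2+6\beta_0)},
\end{equation}
which is also true if $\inf D_i=d_i$. The following bound for the slope is the main estimate.

\begin{lemma}\label{slope}
Assume \eqref{hyp}, $F=F_0$ and $\delta\le10^{-4}\beta h^2$. Every solution $\eta\in\U$ of \eqref{reg} satisfies $\cos\theta\ge\epsilon/2$, where $\epsilon$ is defined in \eqref{eps}.
\end{lemma}

\begin{proof}
We have $|\eta|\le h_{\max}$. For $\rho>0$ this is enforced by the walls, and for $\rho=0$ it is Lemma \ref{crest} in appendix \ref{B}. Let $k_i=h_{\max}/d_i\ge1$ and $t_i=\zeta_i/d_i\in(-1,k_i]$. Suppose that $s=\epsilon^{-1}\cos\theta_m<1/2$. At a maximum of $|p|$ we insert $\alpha\le2\beta/h_{\max}^2$ in \eqref{ff} and divide by $3\beta_0=2\beta\epsilon$. The result is
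\[
s\ge\sum\frac{r_id_i}{3\beta_0}\bigg[\frac1\epsilon\Big(1-\frac{t_i^2}{k_i^2}\Big)+t_i-1+\frac{T_i}{d_i}\bigg].
\]
By Lemma \ref{force},
\[
\frac{T_i}{d_i}\ge\max\Big\{\frac{\sin^2\theta_m}{\theta_m^2(1+t_i)},\frac1{1+k_i}\Big\}.
\]
Lemma \ref{alg} in appendix \ref{A} now shows that each square bracket is larger than $s$. The weights add up to $1$, so this is a contradiction.
\end{proof}

\section{Mountain pass construction}\label{mp}
We use the mountain pass theorem without a compactness condition \cite[Theorem 2.2]{BN}. Let $I$ be a $C^1$ functional on a Banach space with $I(0)=0$. Suppose that $I\ge\ell_0>0$ on a sphere centered at $0$, and that $I(e)\le0$ for some $e$ outside that sphere. Then there is a sequence along which $I'\to0$ and $I\to\ell$, where $\ell_0\le\ell\le\max_{0\le t\le1}I(te)$. Mountain pass methods were applied to periodic gravity waves in \cite{BST}.

Let $\Phi$ be a smooth function with $\Phi(0)=0$ and $\Phi'\ge1$, and put $J=\Phi(\E)-\K$. The function $\Phi$ will make the sequence bounded, at the price of a possible change in the wave speed. It plays the role of the parameter in Struwe's monotonicity method \cite{St}.

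\begin{lemma}\label{ps}
Let $\eta_*\in C_c^\infty(\R)\setminus\U$ satisfy $t\eta_*\in\U$ for $0\le t<1$. There are $\eta_n\in\U$ with $J'(\eta_n)\to0$ and $J(\eta_n)\to\ell\in(0,\Phi(\E(\eta_*))]$. With $\lambda_n=\Phi'(\E(\eta_n))$ and $C=C(\rho,h)$, we have for large $n$
\begin{equation}\label{Kn}
\K(\eta_n)\le C\norm{\eta_n}_{H^1}\big(\lambda_n\E(\eta_n)\big)^{1/2}.
\end{equation}
Suppose that $\E(\eta_n)$ is bounded and $\lambda_n\to\lambda$. Then every sequence of translates of the $\eta_n$ has a subsequence which converges, weakly in $H^2$ and in $C^1_{\rm loc}$, to a solution in $\U$ of \eqref{reg} with parameters $(\lambda\alpha,\lambda\beta,\lambda\delta)$. At least one such limit is nonzero.
\end{lemma}

\begin{proof}
If $\inf D_i\to0$ while $\norm p_\infty$ stays bounded, then $\int\zeta_i^2/D_i\to\infty$, and so $\K\to\infty$ by \eqref{K1}. Thus $J\to-\infty$ at each boundary point of $\U$. Let $\tau$ be smooth and nondecreasing, with $\tau(s)=s$ for $s\ge0$ and $\tau(s)=-1$ for $s\le-2$. Then $\tau\circ J$, extended by $-1$ outside $\U$, is $C^1$ on $H^2(\R)$. By \eqref{small} it satisfies the hypotheses of the mountain pass theorem, with $e=t\eta_*$ and $t$ close to $1$. This gives the sequence.

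For large $n$ we have $\E(\eta_n)\ge\ell'$ for some $\ell'>0$, because $\Phi(\E)\ge J$. Hence
\[
\K'(\eta_n)\eta_n=\lambda_n\E'(\eta_n)\eta_n+o(\norm{\eta_n}_{H^2})\le3\lambda_n\E(\eta_n),
\]
and \eqref{Kn} follows from \eqref{K2}.

If $\E(\eta_n)$ is bounded, then $\eta_n$ is bounded in $H^2\subset C^{1,1/2}$ and $\K(\eta_n)$ is bounded. So the $D_i$ have a uniform positive lower bound. Any sequence of translates therefore has a subsequence which converges in the stated sense to an element of $\U$, with $q_i$ converging locally uniformly. We may pass to the limit in $J'(\eta_n)\chi$ for $\chi\in C_c^\infty$, which gives the equation. Finally, if $\norm{\eta_n}_{W^{1,\infty}}\le a$, then \eqref{small} gives $a\ell'\le J'(\eta_n)\eta_n$. This fails for large $n$, so suitable translates have a nonzero limit.
\end{proof}

The next lemma removes the regularization.

\begin{lemma}\label{limit}
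Let $F=F_0$, and let $\eta_n\in\U\setminus\{0\}$ solve \eqref{reg} with $\delta=\delta_n\to0$. If $\eta_n$ is bounded in $H^1\cap W^{1,\infty}$, then a subsequence of translates converges in $C^1_{\rm loc}$ to the profile of a smooth solitary wave with $\eta\in H^1$ and $\nabla\phi_i\in L^2$.
\end{lemma}

\begin{proof}
We omit the index $n$ in the estimates, which are all uniform in $n$. We have $|\theta|\le\theta_*<\pi/2$, and \eqref{wall} holds. We first bound $q$ in each layer, following the proof of Zygmund's theorem on conjugate functions. Choose $\gamma>1$ with $\gamma\theta_*<\pi/2$. Let $\omega(z)=1/\cosh(k(z-x_0))$, with $k>0$ so small that $\gamma\theta_*+k\sup D$ is at most a fixed number less than $\pi/2$. Then $|\arg\omega|\le k\sup D$ in $\Omega$. Cauchy's theorem for $(w')^{1+\gamma}\omega$ gives
\[
\int_\Gamma q^{1+\gamma}e^{-i\gamma\theta}\omega\,|dz|=\int_\R\Psi_y(x,0)^{1+\gamma}\omega(x)\,dx .
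\]
The right-hand side is bounded, since $0<\Psi_y(x,0)\le d/\inf D$ by the maximum principle. Taking real parts, we find that $\int_{x_0}^{x_0+1}q^{1+\gamma}dx\le C$ for all $x_0$.

By \eqref{reg} and H\"older's inequality, $|V(x+t)-V(x)|\le C|t|^\mu$ for $|t|\le1$, where $\mu=(\gamma-1)/(\gamma+1)$. At a positive maximum of $p(\cdot+t)-p$, the second derivative of this function is nonpositive. At that point
\[
\beta\big(F_0'(p(x+t))-F_0'(p(x))\big)\le V(x+t)-V(x)\le C|t|^\mu .
\]
A negative minimum is treated in the same way. As $F_0''\ge\cos^3\theta_*$ on the range of $p$, the sequence $\eta_n$ is bounded in $C^{1,\mu}(\R)$.

Since $\E'(\eta_n)\eta_n=\K'(\eta_n)\eta_n$, \eqref{small} shows that $\norm{\eta_n}_{W^{1,\infty}}>a$. After translation, a subsequence therefore converges in $C^1_{\rm loc}$ to a nonzero $\eta\in H^1\cap C^{1,\mu}$ satisfying \eqref{wall}. The functions $q_i$ converge locally uniformly, so \eqref{bern} holds in the sense of distributions. Its right-hand side is of class $C^\mu$. Hence $\eta\in C^{2,\mu}$, and repeated use of the Schauder estimates gives smoothness. The potentials are the harmonic conjugates of the $\psi_i$, whose gradients are square integrable and tend to zero.
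\end{proof}

\subsection{Waves of every subcritical speed}
\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{eps} we have $\beta>\beta_0$. Take $F=F_0$ and $0<\delta\le10^{-4}\beta h^2$. Fix $\eta_*\in C_c^\infty(\R)$ with $\eta_*\le0$ and $\min\eta_*=-h$, and let $M$ be an upper bound for $\E(\eta_*)$ for all these $\delta$. Put $\nu=1-\alpha_0/\alpha$ and $R=7M/\nu$. Let $\Phi(s)=s\varphi(s)$, where $\varphi$ is smooth, nondecreasing and unbounded, $\varphi=1$ on $(-\infty,R]$, and $s\varphi'\le\nu\varphi/6$. Then
\begin{equation}\label{Phi}
s\Phi'(s)\le(1+\nu/6)\Phi(s)\qquad\text{for }s\ge0.
\end{equation}
Let $\eta_n$ be the sequence from Lemma \ref{ps}, and write $\E_n=\E(\eta_n)$, $\K_n=\K(\eta_n)$. By \eqref{Kn} and \eqref{Phi},
\[
\Phi(\E_n)\le\ell+1+C_\delta\big(\E_n\Phi(\E_n)\big)^{1/2}
\]
for large $n$. Since $\Phi(s)/s\to\infty$, the sequence $\E_n$ is bounded, and we may assume that $\lambda_n\to\lambda\ge1$. We must show that $\lambda=1$ and find a bound independent of $\delta$.

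The parameters $(\lambda\alpha,\lambda\beta,\lambda\delta)$ satisfy the hypotheses of Lemma \ref{slope}, with $\epsilon/\lambda$ in place of $\epsilon$. We translate each $\eta_n$ so that its steepest point is at $x=0$, and apply that lemma to the limits. This shows that
\begin{equation}\label{asym}
\liminf_{n\to\infty}\ \min_x\cos\theta_n\ge\frac{\epsilon}{2\lambda}.
\end{equation}
We have $3F_0-pF_0'=(2-\cos\theta)F_0$ and $p^2=(1+1/\cos\theta)F_0$. Therefore
\[
\lambda\beta(3F_0-pF_0')-\frac{3\beta_0}4p^2
=\lambda\beta F_0\Big[1-\frac\epsilon\lambda+(1-\cos\theta)\Big(1-\frac{\epsilon}{2\lambda\cos\theta}\Big)\Big].
\]
By \eqref{eps} and \eqref{asym}, the square bracket for $\eta_n$ is at least $\nu-o(1)$, uniformly in $x$. We also have $\lambda\alpha-\alpha_0\ge\nu\lambda\alpha$. Summing \eqref{K3} over the layers gives $3\K-\K'(\eta)\eta\le\int(\frac12\alpha_0\eta^2+\frac34\beta_0p^2)\,dx$. Together these inequalities yield
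\[
3(\lambda_n\E_n-\K_n)-J'(\eta_n)\eta_n\ge\nu\lambda_n\E_n-o(1).
\]
Using \eqref{Phi} we conclude that
\[
\K_n\le(1-\nu/3)\lambda_n\E_n+o(1)\le(1-\nu/6)\Phi(\E_n)+o(1).
\]
Since $\Phi(\E_n)-\K_n\to\ell\le\Phi(M)=M$, it follows that $\limsup\E_n\le6M/\nu<R$. Hence $\lambda=1$.

Lemma \ref{ps} now provides a nonzero solution $\eta_\delta$ of \eqref{reg}. It satisfies $\E(\eta_\delta)\le R$ by weak lower semicontinuity and $\cos\theta\ge\epsilon/2$ by Lemma \ref{slope}. So $\eta_\delta$ is bounded in $H^1\cap W^{1,\infty}$ as $\delta\to0$, and Lemma \ref{limit} completes the proof.
\end{proof}

\subsection{Slow waves}\label{slowex}
If only one layer is shallow, the walls no longer give the bound for $\eta$ that is needed in \eqref{ff}. For slow waves the mountain pass level gives it instead.

\begin{proof}[Proof of Theorem \ref{slow}(iii)]
We may decrease $A>h_{\min}$ so that $BA^2<2$. For $0\le y\le A$ define $\Theta(y)\in[0,\pi/2)$ by $1-\cos\Theta=By^2/2$, and put $e(y)=2\int_0^y\sin\Theta$. Fix $P>\tan\Theta(A)$, and choose $F$ so that $F=F_0$ on $[-P,P]$ and $\inf F''>0$. For $|\eta|\le A$ we have the usual inequality of Modica--Mortola type,
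\[
F(p)+\tfrac B2\eta^2\ge\sqrt{1+p^2}-\cos\Theta(|\eta|)\ge|p|\sin\Theta(|\eta|),
\]
with equality if $|p|=\tan\Theta(|\eta|)$. Consequently $\E(\eta)\ge\beta e(A)$ whenever $\norm\eta_\infty\ge A$.

Let $u$ be the even function with $u(0)=h_{\min}$ and $u_x=-\tan\Theta(u)$ for $x>0$. It lies in $H^1$, and $\int(F(u_x)+\frac B2u^2)\,dx=e(h_{\min})<e(A)$. We approximate $u$ in $H^1$ by a nonnegative function in $C_c^\infty$ with maximum $h_{\min}$, and choose the sign so that it touches a nearest wall. This gives a function $\eta_*$ as in Lemma \ref{ps} and a number $e_*<e(A)$, both independent of $\beta\ge1$, such that $\E(\eta_*)\le\beta e_*$ for small $\delta$.

Apply Lemma \ref{ps} with $\Phi(s)=s$. Now $\norm\eta_{H^1}^2\le C\E(\eta)/\beta$, so \eqref{Kn} gives $\K(\eta_n)\le C\beta^{-1/2}\E(\eta_n)$, with $C$ independent of $\beta$ and $\delta$. For large $\beta$ it follows that
\[
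\limsup\E(\eta_n)\le\frac{\beta e_*}{1-C\beta^{-1/2}}<\beta e(A).
\]
We obtain a nonzero solution $\eta_\delta$ of \eqref{reg} with $\E(\eta_\delta)<\beta e(A)$, and hence $|\eta_\delta|\le A$. Since $T_i,D_i>0$, \eqref{ff} gives $\cos\theta\ge\cos\Theta(A)-3\beta_0/\beta$. For large $\beta$ this implies $|p|\le P$. So $\eta_\delta$ solves \eqref{reg} with $F=F_0$, and Lemma \ref{limit} applies as $\delta\to0$.
\end{proof}

\section{Amplitude and nonexistence of slow waves}\label{non}
\begin{proof}[Proof of Theorem \ref{slow}(i) and (ii)]
It suffices to consider $\kappa\le\min(1,h)/10$ with $(4+2B)\kappa\le1/4$. Constants may depend on $\rho,h,B,\kappa$, but not on $\beta$ or on the wave, and $\beta$ is assumed to be large. For any solitary wave, \eqref{e2} and the decay conditions provide stream functions $\psi_i$ and $\Psi_i$ with the boundary values of section \ref{form}. We do not assume that the energy is finite.

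\emph{Step 1: a local estimate.} Consider one layer, and let $\chi\in C_c^1(\{y>0\})$. We have $0\le\Psi\le d$. Testing $\Delta\Psi=0$ with $\chi^2(d-\Psi)$ gives the first of the inequalities
\begin{equation}\label{loc}
\iint_\Omega\chi^2|\nabla\Psi|^2\le4d^2\iint|\nabla\chi|^2,\qquad
\Big|\int_\Gamma\chi q^2(1-i\zeta_x)\,dx\Big|\le\iint_\Omega|\nabla\chi||\nabla\Psi|^2 .
\end{equation}
The second is Stokes' theorem for $\chi\,dZ$; see \eqref{dZ}. Let $I=[-h+\kappa,1-\kappa]$. Using \eqref{loc} with two nested cutoffs, we see that the integral of $q_i^2$ over the part of any unit interval where $\eta\in I$ is at most $C$. Thus \eqref{bern} gives
\begin{equation}\label{stat}
\Big|\sin\theta(x')-\sin\theta(x)-B\int_x^{x'}\eta\Big|\le\frac C\beta(1+x'-x)\qquad\text{if }\eta\in I\text{ on }[x,x'].
\end{equation}

\emph{Step 2: we have $\norm\eta_\infty>2\kappa$.} Otherwise every unit interval contains a point where $|p|\le4\kappa$, and \eqref{stat} gives $|\sin\theta|\le1/2$ everywhere. In each layer $\xi=\zeta y/D$ then satisfies $|\nabla\xi|\le C(|\eta|+|p|)\le C$. Take all integrals over $|x|<L$ and let $L\to\infty$. Green's formula gives $\iint\nabla\psi\cdot\nabla(\psi-\xi)=o(1)$, so $\iint|\nabla\psi|^2\le\iint|\nabla\xi|^2+o(1)$. Multiplying \eqref{bern} by $\eta$ and using \eqref{flux}, we get
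\[
\int(\alpha\eta^2+\beta p\sin\theta)\,dx=\sum r_i\iint(\nabla\psi_i+Q_i)\cdot\nabla\xi_i+o(1)\le C\int(\eta^2+p^2)\,dx+o(1).
\]
For large $\beta$ this forces $\eta\equiv0$.

\emph{Step 3: the interface cannot turn back.} Let $x_1\le\infty$ be the first point where $\eta$ reaches an endpoint of $I$. We claim that no $x'\le x_1$ has $p(x')=0$ and $|\eta(x')|\ge2\kappa$. Suppose for instance that $p(x')=0$ and $\eta(x')\le-2\kappa$; the other sign is handled in the same way. Let $x''$ be the last point before $x'$ where $\eta=-\kappa$. By \eqref{stat},
\[
\sin\theta(x)\ge B\kappa(x'-x)-\frac C\beta(1+x'-x)\qquad\text{on }[x'',x'].
\]
On this interval, therefore, $p\ge0$ for $x\le x'-1$ and $p\ge-4C/\beta$ elsewhere. Hence $\eta(x')-\eta(x'')\ge-4C/\beta>-\kappa$, a contradiction.

By Step 2 and the claim, $|\eta|$ does not attain its maximum before $x_1$. So $x_1$ is finite. If $\rho=0$, then \eqref{bern} at a positive maximum of $\eta$ gives $\eta\le1/(2\alpha)$, so the endpoint reached is $-h+\kappa$. This proves (i).

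\emph{Step 4: the horizontal force.} Suppose that $\eta(x_1)=-h+\kappa$, and let $x_0$ be the first point where $\eta=-2\kappa$. By Step 3, $p<0$ on $[x_0,x_1]$, and by \eqref{stat}, $x_1-x_0\le C$. In the coordinates of the lower layer choose a cutoff $\chi\ge0$, supported in $(x_0-1,x_1+1)\times(\kappa,h-2\kappa)$ and equal to $1$ on $[x_0,x_1]\times[2\kappa,h-3\kappa]$. On the boundary of $\Omega\cap\{x<x_1\}$ it vanishes except on the arc over $[x_0,x_1]$. We apply Stokes' theorem in this smaller domain, as in \eqref{loc}, and take the imaginary part. This gives
\[
\int_S q_2^2|p|\,dx\le C,\qquad S=\{x\in[x_0,x_1]:-h+2\kappa\le\eta\le-3\kappa\}.
\]
Now multiply \eqref{bern} by $p$ and integrate over the interval $S$. Since $p(\sin\theta)_x=-(\cos\theta)_x$ and $0<\cos\theta\le1$,
\[
\beta\ge\frac\alpha2\big((h-2\kappa)^2-9\kappa^2\big)-\frac12\int_S(q_2^2+\rho)|p|\,dx .
\]
If instead $\rho>0$ and $\eta(x_1)=1-\kappa$, the same argument applies to the upper layer. In both cases
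\[
B\big((h_{\min}-2\kappa)^2-9\kappa^2\big)\le2+C/\beta .
\]
If $Bh_{\min}^2>2$, this is false once $\kappa$ is fixed small enough and $\beta$ is large. This proves (ii).
\end{proof}

\appendix
\section{An elementary inequality}\label{A}
\begin{lemma}\label{alg}
Let $0<\epsilon\le1$, $0\le s<1/2$, $\vartheta=\arccos(\epsilon s)$, $k\ge1$ and $-1<t\le k$. Then
\[
G:=\frac1\epsilon\Big(1-\frac{t^2}{k^2}\Big)+t-1+\max\Big\{\frac{\sin^2\vartheta}{\vartheta^2(1+t)},\frac1{1+k}\Big\}>s .
\]
\end{lemma}

\begin{proof}
We always have $G\ge t-t^2/k^2+1/(1+k)$. This function of $t$ is concave, and it is at least $1/2$ at $t=1/2$ and at $t=k$. So we may assume that $t\le1/2$.

Let $u=\epsilon s\in[0,1/2]$. Then $\vartheta\le\pi/2-u$, and
\[
1-u^2-\Big(\frac25+\frac u2\Big)\Big(\frac\pi2-u\Big)^2
=\Big(1-\frac{\pi^2}{10}\Big)+\Big(\frac{2\pi}5-\frac{\pi^2}8\Big)u+\Big(\frac\pi2-\frac75\Big)u^2-\frac{u^3}2 .
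\]
The first three coefficients are positive, so this polynomial divided by $u^3$ is decreasing. Its value at $u=1/2$ is $\frac34-\frac{13}{80}(\pi-1)^2>0$. Hence $\sin^2\vartheta/\vartheta^2\ge\frac25+\frac u2$.

Put $m=1+t\in(0,3/2]$. Since $1-t^2/k^2\ge m(2-m)$ and $1/\epsilon\ge2-\epsilon$,
\[
m(G-s)\ge\Pi(\epsilon,s):=(2-\epsilon)m^2(2-m)+m(m-2)+\frac25+\frac{\epsilon s}2-sm .
\]
The function $\Pi$ is affine in each variable, so it suffices to check that it is positive at the corners of $[0,1]\times[0,1/2]$. For $-1<t\le1/2$,
\[
\Pi(0,0)\ge\Pi(1,0)=\frac25+t-t^3\ge\frac25-\frac2{3\sqrt3}>0,\qquad
\Pi(1,\tfrac12)=\frac3{20}+\frac t2-t^3\ge\frac3{20}-\frac1{3\sqrt6}>0 .
\]
If $m\ge1/2$, then $\Pi(0,\frac12)-\Pi(1,\frac12)=m^2(2-m)-\frac14>0$. If $m\le1/2$, then
\[
\Pi(0,\tfrac12)=\frac25-\frac52m+5m^2-2m^3\ge\frac25-\frac52m+4m^2\ge\frac25-\frac{25}{64}>0 .\qedhere
\]
\end{proof}

\section{The height of a crest}\label{B}
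\begin{lemma}\label{crest}
Let $\rho=0$. Under the hypotheses of Lemma \ref{slope}, $\eta\le h$.
\end{lemma}

\begin{proof}
Since $\alpha h>1$ and $\alpha h^2\le2\beta$, \eqref{reg} gives
\begin{equation}\label{Vx}
V_x>\alpha(\eta-h/2)>-3\beta/h .
\end{equation}
Suppose that $\max\eta=\eta(0)>h/2$. After a reflection in $x$ we may assume that $V(0)\ge0$. Let $x_2>0$ be the first point where $\eta=h/2$. Then $V>0$ on $(0,x_2]$. We have
\[
\delta p_{xx}-(\beta\cos\theta)p=-V,\qquad p(0)=0,\qquad p_x(0)\le0 .
\]
Regarded as a linear initial value problem, this has a positive Green's function, because $\beta\cos\theta>0$. So $p<0$ on $(0,x_2]$, and then $p_{xx}<0$ and $p_x<0$ there. Moreover $(\frac\delta2p_x^2-\beta F_0(p))_x=-Vp_x\ge0$, so $\delta p_x^2\ge2\beta F_0(p)$ on $[0,x_2]$.

Suppose that $p(x_2)\le-1$. For $x\ge x_2$, and as long as $p\le-1$, \eqref{Vx} gives $\delta p_{xx}\le-\beta/\sqrt2+3\beta(x-x_2)/h$. Hence $p$ keeps decreasing on $[x_2,x_2+h/5]$. As $\eta>-h$, we get $|p(x_2)|h/5\le3h/2$.

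In all cases, therefore, $|p|\le8$ on $[0,x_2]$. There $F_0(p)\ge p^2/10$, so $|p|\le(5\delta/\beta)^{1/2}|p_x|$. Integrating, we find that $\eta(0)-h/2\le8(5\delta/\beta)^{1/2}<h/2$.
\end{proof}

\end{document}
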